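# A counterexample to Kobayashi's conjecture on measure hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kobayashi conjectured that every measure hyperbolic projective manifold is of general type. We disprove this in every dimension $n\ge4$. Almost every principally polarized abelian variety of dimension $n\ge 4$ has a smooth blow-up that is measure hyperbolic, and there are also simply connected counterexamples. Consequently, measure hyperbolicity, dominability by $\mathbb C^n$ and the Oka property are not birational invariants of projective manifolds.

## 1. Introduction

Let $X$ be a complex manifold of dimension $n$, and let $\mathbb B^\ell\subset\mathbb C^\ell$ be the unit ball. The Kobayashi–Eisenman pseudometric of a decomposable vector $\xi\in\bigwedge^\ell T_xX$ is
$$e_\ell(\xi)=\inf\{1/R:\ F:\mathbb B^\ell\to X\text{ holomorphic},\ F(0)=x,\ F_*(\partial_1\wedge\dots\wedge\partial_\ell)=R\xi\}.$$
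Call $X$ *pseudo-$\ell$-hyperbolic* if $e_\ell$ dominates a continuous pseudometric that is positive outside a proper analytic subset. A pseudo-$n$-hyperbolic manifold is *measure hyperbolic*: the pseudovolume form $e_n^2$ gives positive mass to every nonempty open set.

Kobayashi and Ochiai proved that projective manifolds of general type are pseudo-$n$-hyperbolic. The converse is the following conjecture; see [Ko, Ch. 7] and [De, Conjecture 3.2].

**Conjecture (Kobayashi).** A measure hyperbolic projective manifold is of general type.

### Previous results

The conjecture holds for surfaces, by Green–Griffiths [GG] and Mori–Mukai [MM]. Buzzard and Lu [BL] showed that the complement of a finite set in a two-dimensional torus is even dominable by $\mathbb C^2$. Voisin [Vo] proved the vanishing of a modified pseudovolume form on many Calabi–Yau manifolds.

Motivated by the conjecture, Etesse [Et] proved that a compact manifold on which $e_{n-1}$ is uniformly positive has finitely many automorphisms. He also recorded the expectation that, for projective manifolds, pseudo-$\ell$-hyperbolicity does not depend on $\ell$.

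The analogous question for $\ell=1$ was settled affirmatively in 2026. OpenAI [OA] proved that compact hyperbolic Kähler manifolds have ample canonical bundle. This was extended by Zhang [Zh], Li–Sun–Wang–Zhou [LSWZ] and Qin–Tian [QT]. In particular, pseudo-Kobayashi hyperbolic projective varieties are of general type [QT].

### New results

We show that the answer is negative for all $\ell\ge4$. Abelian varieties carry flat metrics, and linear maps carry operator norms.

**Theorem A.** *For every $n\ge4$ there are an abelian variety $A$ of dimension $n$, a composite $\pi:X\to A$ of blow-ups along connected smooth centres of codimension two, and $c>0$, such that on $X$*
$$e_\ell(\xi)\ge c\,|\pi_*\xi|\qquad(4\le \ell\le n).$$
*Thus $X$ is a measure hyperbolic projective manifold of Kodaira dimension zero.*

This follows from a theorem of Bloch type. For $\Omega$ in the Siegel upper half space, put $\Lambda_\Omega=\mathbb Z^n+\Omega\mathbb Z^n$.

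**Theorem B.** *Let $n\ge4$. For Lebesgue almost every $\Omega$ and every projective embedding of $A=\mathbb C^n/\Lambda_\Omega$, there are smooth linear sections $Z_1,\dots,Z_N\subset A$ of codimension two and a constant $C$ with the following property. Every holomorphic map $G:\mathbb B^4\to A$ with*
$$|{\textstyle\bigwedge^4}dG(0)|\cdot|dG(0)|^{1/5}>C$$
*meets some $Z_j$ transversally at some point.*

*One can arrange that the $2N$ hyperplane sections defining the $Z_j$ have simple normal crossings and contain no $2$-torsion point.*

**Corollary C.** *Let $n\ge4$.*

1. *There are pseudo-$n$-hyperbolic projective $n$-folds of each Kodaira dimension $0,\dots,n-4$.*
2. *There is a simply connected projective $n$-fold of Kodaira dimension zero that is pseudo-$\ell$-hyperbolic for $4\le\ell\le n$.*
3. *Every holomorphic map from $\mathbb C^m$ to $A\setminus\bigcup Z_j$ has rank at most $3$, and $X$ is not dominable by $\mathbb C^n$. Some projective Oka $n$-fold has a non-Oka blow-up along a connected submanifold.*
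4. *$X$ contains a dense entire curve, so it is not pseudo-$1$-hyperbolic. There is also a nondegenerate holomorphic map $(\mathbb B^1\setminus\{0\})\times\mathbb B^{n-1}\to X$ with no meromorphic extension to $\mathbb B^1\times\mathbb B^{n-1}$.*

Part 4 refutes the expected equivalence of the intermediate pseudo-hyperbolicities. It also shows that pseudo-$n$-hyperbolicity does not imply the pseudo-$n$-Picard hyperbolicity of [Et]. The earlier non-Oka blow-ups in [Ku, Du] have noncompact centres.

### Scope

Dimension three remains open, and two variants of the conjecture are not decided here.

The first uses Yau's birationally invariant pseudovolume form, defined by meromorphic maps [Ya, Vo]. That form vanishes on $X$. So the holomorphic and meromorphic forms can differ, a question raised in [Ts].

The second, used in [Et], assumes that $e_n$ is uniformly positive on the whole compact manifold. Our lower bound degenerates along a divisor, as it may for manifolds of general type. Indeed, uniform positivity fails on every blow-up along a submanifold of codimension two, even one of general type (Remark 8). It does hold on the quasi-projective manifold $A\setminus\bigcup Z_j$.

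### Method

A map with large Jacobian contains an almost isometric bidisc of radii roughly $S$ and $S^{-2/5}$, with $S$ large. On the other hand, a nearly straight disc of radius slightly more than $\varepsilon^{-2}$ comes within roughly $\varepsilon$ of a suitable random linear section of codimension two, except with probability a power of $\varepsilon$. At resolution $\varepsilon$ there are only polynomially many such discs. Hence finitely many sections suffice for all discs at all small scales. Since $2/5<1/2$, the bidisc crosses one of the sections.

The idea of obtaining volume hyperbolicity from an unavoidable set is due to Rosay and Rudin [RR], and Kusakabe [Ku] applied it to blow-ups. Their discrete subsets of $\mathbb C^n$ are built shell by shell, with new points for each scale. Here one algebraic set must work at every scale. Our second moment estimate adapts Kaufman's proof of Marstrand's projection theorem [Ka].

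**Notation.** We write $d$ for the distance on $A$ and $D_r=\{z\in\mathbb C:|z|<r\}$. Maps from balls to $A$ are identified with their lifts to $\mathbb C^n$. The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends only on data already fixed.

## 2. Lattice points near complex lines

For a lattice $\Lambda\subset\mathbb C^n$ and $v\neq0$, put
$$K_v(L,\rho)=\{x:|x|\le L,\ \operatorname{dist}(x,\mathbb Cv)\le\rho\},\qquad N_v(L,\rho)=\#(\Lambda\cap K_v(L,\rho)).$$

**Lemma 1.** *Let $n\ge4$. For almost every $\Omega$, the lattice $\Lambda=\Lambda_\Omega$ satisfies*
$$N_v(L,\rho)\lesssim L+L^2\rho^{7/3}\tag{1}$$
*uniformly for $v\ne0$, $L\ge1$ and $0<\rho\le1$.*

*Proof.* Let $\Omega$ range over a compact subset of the Siegel space. Define $T_\Omega:\mathbb C^{2n}\to\mathbb C^n$ by $T_\Omega(p,q)=p+\Omega q$. Its restriction to $\mathbb R^{2n}$ is uniformly bi-Lipschitz.

For a rational subspace $W\subset\mathbb R^{2n}$ of dimension $k$, let $H(W)\ge1$ be the covolume of $W\cap\mathbb Z^{2n}$. For $k=2,3,4$, let $m_\Omega(W)$ be the least singular value of $T_\Omega$ on $W_{\mathbb C}=W\otimes\mathbb C$.

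*A Diophantine estimate.* Fix a unit vector $y=(p,q)\in\mathbb C^{2n}$. If $|T_\Omega y|\le t$ for some $\Omega$ and small $t$, then $|q|\gtrsim1$. The map $\Omega\mapsto\Omega q$ from symmetric matrices to $\mathbb C^n$ is then uniformly surjective. So the set of $\Omega$ with $|T_\Omega y|\le t$ has measure $\lesssim t^{2n}$. Since $\mathbb P(W_{\mathbb C})$ has a $t$-net of size $\lesssim t^{-2(k-1)}$,
$$\operatorname{meas}\{\Omega:m_\Omega(W)\le t\}\lesssim t^{2(n-k+1)}.$$

By Minkowski's second theorem, $W$ is spanned by $k$ integer vectors whose lengths have product $\lesssim H(W)$. Hence there are $\lesssim H^{2n}(\log 2H)^k$ subspaces with $H(W)\le H$.

Put $(\beta_2,\beta_3,\beta_4)=(\frac75,\frac52,\frac92)$. Then $\beta_k>n/(n-k+1)$, because $n\ge4$. By Borel–Cantelli, almost every $\Omega$ satisfies $m_\Omega(W)\gtrsim H(W)^{-\beta_k}$ for all $W$ of dimension $k=2,3,4$. Fix such an $\Omega$.

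A complex subspace of $W_{\mathbb C}$ of dimension greater than $k/2$ contains a nonzero real vector. So all but at most $\lfloor k/2\rfloor$ singular values of $T_\Omega|_{W_{\mathbb C}}$ are $\gtrsim1$. The product of all $k$ singular values therefore satisfies
$$\Delta(W)\gtrsim H(W)^{-1-\tau_k},\qquad(\tau_2,\tau_3,\tau_4)=(\tfrac25,\tfrac32,8).\tag{2}$$

*Counting.* Put $K=K_v(L,\rho)$. Let $V=T_\Omega W$ be the real span of $\Lambda\cap K$, and write $k=\dim W$ and $H=H(W)$. If $k\le1$, then $N_v(L,\rho)\lesssim L$.

Suppose $k\ge2$. The symmetric convex body $K\cap V$ contains $k$ independent lattice vectors, so its dilate by $k$ contains a fundamental domain of $\Lambda\cap V$. Thus
$$N_v(L,\rho)\lesssim\operatorname{vol}_k(K\cap V)/H.$$
This volume is comparable to the largest volume of a parallelepiped spanned by $x_1,\dots,x_k\in K\cap V$.

Decompose the $x_i$ along $\mathbb Cv$ and $v^\perp$. Their real exterior product has norm $\lesssim L^2\rho^{k-2}$, which proves (1) when $k\ge5$. Their complex exterior product has norm $\lesssim L\rho^{k-1}$. For $k\le4$, the ratio of the complex norm to the real norm is comparable to $\Delta(W)$. With $\tau=\tau_k$, (2) gives
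$$N_v(L,\rho)\lesssim\min\big(L^2\rho^{k-2}H^{-1},\,L\rho^{k-1}H^{\tau}\big)\le L^{\frac1{1+\tau}}\big(L^2\rho^{\,k-2+(k-1)/\tau}\big)^{\frac\tau{1+\tau}}.$$
For $k=2,3,4$, the exponent $k-2+(k-1)/\tau$ equals $\frac52,\frac73,\frac{19}8$. Each is at least $\frac73$, so (1) follows. ∎

From now on, fix $A=\mathbb C^n/\Lambda\subset\mathbb P^M$ satisfying (1).

**Lemma 2.** *For all sufficiently small $\eta$ and every $v$ with $|v|\ge1$, there is a real $4$-dimensional subspace $V\subset\mathbb C^n$ with the following property. For each $y\in V$ with $|y|\le1$, there is $z\in\mathbb C$ with $|z|\le\eta^{-8n}$ and $d(zv,y)\le\eta$.*

*Proof.* We may assume $|v|=1$. Write $x^\perp$ for the projection of $x$ to $v^\perp$. Put $\tau=\eta^{2n}$, $L=\tau^{-2}$ and $K=K_v(L,\eta)$. Some translate of $\frac12K$ contains $\gtrsim L^2\eta^{2n-2}$ lattice points. Taking differences gives $N_v(L,\eta)\gtrsim L^2\eta^{2n-2}$.

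Suppose that all $\lambda^\perp$ with $\lambda\in\Lambda\cap K$ lie within $\tau$ of one real line. They are then covered by $O(\eta/\tau)$ balls of radius $2\tau$. Taking differences in the most populated ball gives
$$N_v(2L,4\tau)\gtrsim L^2\eta^{2n-3}\tau=L^2\tau^2\eta^{-3}.$$
But (1) gives $N_v(2L,4\tau)\lesssim L^2\tau^2$, a contradiction for small $\eta$.

Hence there are $\lambda_1,\lambda_2\in\Lambda\cap K$ with $|\lambda_1^\perp|>\tau$ and $\operatorname{dist}(\lambda_2^\perp,\mathbb R\lambda_1^\perp)>\tau$. Set $V=\mathbb Cv+\mathbb R\lambda_1^\perp+\mathbb R\lambda_2^\perp$.

If $y=z_0v+t_1\lambda_1^\perp+t_2\lambda_2^\perp$ has norm at most $1$, then $|z_0|\le1$ and $|t_i|\le\eta\tau^{-2}$. Rounding the $t_i$ to integers moves $y$ by at most $\eta$. The resulting point is congruent modulo $\Lambda$ to $zv$, where
$$|z|\le1+2(\eta\tau^{-2}+1)L\le\tau^{-4}=\eta^{-8n}.\qquad∎$$

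## 3. An energy estimate for long discs

For small $\varepsilon>0$, put
$$\delta=\frac1{30n},\qquad\sigma=\varepsilon^\delta,\qquad r_\varepsilon=\varepsilon^{-2}\sigma^{-1},\qquad R_\varepsilon=\varepsilon^{-2}\sigma^{-5}.$$
An *$\varepsilon$-disc* is a holomorphic map $\gamma:D_{R_\varepsilon}\to\mathbb C^n$ such that, for some unit vector $e$ and all $z$,
$$\langle\gamma'(z),e\rangle=1,\qquad|\gamma'(z)|\le2,\qquad|\gamma''(z)-\gamma''(0)|\le\tfrac12|\gamma''(0)|.\tag{3}$$

Given an $\varepsilon$-disc, write
$$v=\gamma'(0),\qquad\kappa=|\gamma''(0)|,\qquad r=\min\big(r_\varepsilon,\sqrt{\sigma/\kappa}\big),$$
with $r=r_\varepsilon$ if $\kappa=0$. Cauchy's estimate gives $\kappa\le2/R_\varepsilon$, so
$$r\gtrsim\varepsilon^{-1}\sigma^{-2},\qquad\kappa r^2\le\sigma,\qquad\kappa r\lesssim\varepsilon.\tag{4}$$
Let $\mu$ be the probability measure on $A$ obtained by pushing forward normalized area on $D_r$ by $\gamma$.

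**Lemma 3.** *Uniformly over all $\varepsilon$-discs,*
$$\mathcal E:=\iint_{d(x,y)\le\sigma}\frac{d\mu(x)\,d\mu(y)}{(d(x,y)+\varepsilon)^4}\lesssim\sigma^{1/4}.$$

*Proof.* Write $\gamma(z)=\gamma(0)+zv+h(z)$. Then $h$ takes values in $e^\perp$, with $|h'(z)|\le2\kappa|z|$ and $|h(z)|\le\kappa|z|^2$. Write each $\lambda\in\Lambda$ as $lv+\lambda'$, where $l=\langle\lambda,e\rangle$ and $\lambda'\in e^\perp$.

For $z,w\in D_r$, put $\Delta=|\gamma(z)-\gamma(w)-\lambda|$. Then $|z-w-l|\le\Delta$. If $\Delta\le\sigma$, then $|l|\le3r$ and $|\lambda'|\le5\sigma$. Only such $\lambda$ contribute to $\mathcal E$, and we restrict to them.

Set $q(w)=\gamma(w+l)-\gamma(w)-\lambda$. Since $\gamma$ is $2$-Lipschitz, $|q(w)|\le3\Delta$. Integrating in $z$ with respect to area,
$$\int_{D_r}(\Delta+\varepsilon)^{-4}\lesssim\int_{\mathbb C}\big(|z-w-l|+|q(w)|+\varepsilon\big)^{-4}\lesssim(|q(w)|+\varepsilon)^{-2}.$$

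Put $\rho_\lambda=\varepsilon+\kappa r|l|+|\lambda'|$, so that $\varepsilon\le\rho_\lambda\le9\sigma$. We claim that
$$\frac1{r^2}\int_{D_r}(|q|+\varepsilon)^{-2}\lesssim\rho_\lambda^{-2}\log(1/\varepsilon).\tag{5}$$
We have $|q(w)+\lambda'|=|h(w+l)-h(w)|\le8\kappa r|l|$. If $\kappa r|l|\le\rho_\lambda/20$, this gives $|q|+\varepsilon\ge\rho_\lambda/2$, and (5) follows.

Suppose instead that $\kappa r|l|>\rho_\lambda/20$. By (3), $|q'-l\gamma''(0)|\le\kappa|l|/2$. If $w_0$ minimizes $|q|$ on $\overline{D_r}$, then
$$|q(w)|\ge\tfrac12|q(w)-q(w_0)|\ge\tfrac14\kappa|l|\,|w-w_0|\ge\frac{\rho_\lambda|w-w_0|}{80r}.$$
Integration in polar coordinates about $w_0$ proves (5).

Consequently $\mathcal E\lesssim r^{-2}\log(1/\varepsilon)\sum_\lambda\rho_\lambda^{-2}$. If $\rho_\lambda\le\rho$, then
$$\operatorname{dist}(\lambda,\mathbb Cv)\le\rho,\qquad|\lambda|\lesssim1+\min\big(r,\rho/(\kappa r)\big).$$
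Summing over dyadic $\rho$ and using (1), we obtain
$$\mathcal E\lesssim\log^2(1/\varepsilon)\max_{\varepsilon\le\rho\le18\sigma}\left[\rho^{1/3}+\frac1{r^2\rho^2}+\min\Big(\frac1{r\rho^2},\frac1{\kappa r^3\rho}\Big)\right].$$
By (4), the second term in brackets is $\lesssim\sigma^4$. If $r=r_\varepsilon$, then $1/(r\rho^2)\le\sigma$. Otherwise $\kappa r^2=\sigma$, and $1/(\kappa r^3\rho)\le1/(\sigma r\varepsilon)\lesssim\sigma$. Hence $\mathcal E\lesssim\sigma^{1/3}\log^2(1/\varepsilon)\lesssim\sigma^{1/4}$. ∎

## 4. Random linear sections

For a complex $2$-plane $\Pi\subset\mathbb C^n$ and a subspace $T$ of codimension two, put
$$\angle(\Pi,T)=\min\{\operatorname{dist}(u,T):u\in\Pi,\ |u|=1\}.$$

**Proposition 4.** *There are linear sections $Z_1,\dots,Z_N$ of codimension two, in general position as in Theorem B, and $c_0>0$, with the following property. For every sufficiently small $\varepsilon\in\{2^{-k}:k\in\mathbb N\}$, every $\varepsilon$-disc $\gamma$ and every complex $2$-plane $\Pi$, there are $j$, $x\in Z_j$ and $z\in D_{r_\varepsilon}$ with*
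$$d(\gamma(z),x)\le\varepsilon/\sigma,\qquad\angle(\Pi,T_xZ_j)\ge c_0.$$

*Proof.* For a pair $s=(s_1,s_2)$ of linear forms on $\mathbb C^{M+1}$, put $Z_s=A\cap\{s=0\}$.

**Step 1: finitely many local models.** Fix $x_0\in A$, a real $4$-plane $V_0$ and a complex $2$-plane $\Pi_0$. Choose a linear form $s_0$ that does not vanish at $x_0$, and let $\iota:A\setminus\{s_0=0\}\to\mathbb C^M$ be the corresponding affine embedding. Write
$$f_s=s/s_0=b\circ\iota-a,\qquad a\in\mathbb C^2,\quad b\in\operatorname{Hom}(\mathbb C^M,\mathbb C^2).$$
Then $(a,b)$ are linear coordinates on the space of pairs $s$.

Some complex linear map $\mathbb C^n\to\mathbb C^2$ is injective on $V_0$. Indeed, in a suitable complex basis $V_0$ is $\mathbb C^2$, $\mathbb C\times\mathbb R^2$ or $\mathbb R^4$, and we can map each factor $\mathbb R^2$ to $\mathbb C$ by $(t_1,t_2)\mapsto t_1+it_2$. Injectivity is the nonvanishing of a real polynomial, so a generic map is injective on both $V_0$ and $\Pi_0$. Choose $s^*$ so that $f_{s^*}(x_0)=0$ and $df_{s^*}(x_0)$ is such a map.

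Take $t<1/2$ small. By continuity and the implicit function theorem, there are a ball $\mathcal O$ around $s^*$ and open neighbourhoods $U'\subset B(x_0,t)$, $\mathcal V$, $\mathcal P$ of $x_0$, $V_0$, $\Pi_0$, such that for all $s\in\mathcal O$:

* **(a)** $|df_s(x)u|\gtrsim|u|$ whenever $x\in B(x_0,5t)$ and $u\in\Pi\in\mathcal P$;
* **(b)** for all $x\in U'$ and $V\in\mathcal V$, there is $y\in V$ with $|y|<t$ and $f_s(x+y)=0$.

We may assume that $\iota$ is defined and bi-Lipschitz near $\overline{B(x_0,5t)}$. Put $U=B(x_0,4t)$.

By compactness, finitely many of the sets $U'\times\mathcal V\times\mathcal P$ cover the space of triples $(x_0,V_0,\Pi_0)$. Fix these models. By (a), there is $c_0>0$ such that, in every model, $\angle(\Pi,T_xZ_s)\ge2c_0$ for $s\in\mathcal O$, $\Pi\in\mathcal P$ and $x\in Z_s\cap B(x_0,5t)$.

**Step 2: a lower bound at a coarse scale.** Fix an $\varepsilon$-disc $\gamma$ and a plane $\Pi$. Put $\eta=\sigma^3$, so that $\eta^{-8n}=\varepsilon^{-4/5}$. Let $V$ be given by Lemma 2 for $v=\gamma'(0)$.

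The sets $U'$ of the models with $V\in\mathcal V$ and $\Pi\in\mathcal P$ cover $A$. Choose one of these models for which
$$\Sigma=\{w\in D_{r/2}:\gamma(w)\in U'\}$$
has area $\gtrsim r^2$. Define
$$g_\rho(y)=(\pi\rho^2)^{-2}e^{-|y|^2/\rho^2}\quad(y\in\mathbb C^2),\qquad m_\rho(s)=\int_Ug_\rho(f_s(x))\,d\mu(x).$$
We claim that
$$m_\eta(s)\ge c_1\quad\text{for all }s\in\mathcal O,\tag{6}$$
where $c_1>0$ is independent of $\varepsilon$, $\gamma$ and $\Pi$.

Fix $s\in\mathcal O$. Consider the pairs $(w,y)\in\Sigma\times V$ with $|y|\le1$ for which $\gamma(w)+y$ lies within $\eta$ of $Z_s\cap B(x_0,2t)$. By (b), they form a set of measure $\gtrsim r^2\eta^4$. By Fubini's theorem, there is one $y$ for which the corresponding set of $w$ has area $\gtrsim r^2\eta^4$.

Choose $z$ for this $y$ by Lemma 2. By (4), we have $|z|\le\varepsilon^{-4/5}<r/2$ and
$$|\gamma(w+z)-\gamma(w)-zv|\le2\kappa r|z|\lesssim\varepsilon^{1/5}=o(\eta).$$
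For all these $w$, the point $\gamma(w+z)$ is therefore within $3\eta$ of $Z_s\cap B(x_0,2t)$. Hence $\mu\{x\in U:|f_s(x)|\le C\eta\}\gtrsim\eta^4$ for a fixed $C$. This proves (6).

**Step 3: passage to the scale $\varepsilon$.** Let $\mathbb E_b$ denote expectation when the entries of $b$ are independent standard complex Gaussians. We have
$$g_\rho*g_{\rho'}=g_{\sqrt{\rho^2+\rho'^2}},\qquad\mathbb E_b\,g_\rho(bu)=\pi^{-2}(\rho^2+|u|^2)^{-2}.$$
Since $\mathcal O$ is bounded, expanding the square gives
$$\int_{\mathcal O}|m_\varepsilon-m_\eta|^2\,ds\lesssim\mathbb E_b\int_{\mathbb C^2}|m_\varepsilon-m_\eta|^2\,da=\iint_{U\times U}k(|\iota(x)-\iota(y)|)\,d\mu(x)\,d\mu(y),$$
where
$$\pi^2k(u)=(u^2+2\varepsilon^2)^{-2}-2(u^2+\varepsilon^2+\eta^2)^{-2}+(u^2+2\eta^2)^{-2}.$$
Clearly $|k(u)|\lesssim(u+\varepsilon)^{-4}$. The expression is also a second difference of the function $t\mapsto t^{-2}$ with step at most $\eta^2$, so $|k(u)|\lesssim\eta^4u^{-8}$.

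Use the first bound and Lemma 3 where $d(x,y)\le\sigma$, and the second bound elsewhere. This gives
$$\int_{\mathcal O}|m_\varepsilon-m_\eta|^2\,ds\lesssim\sigma^{1/4}+\eta^4\sigma^{-8}\lesssim\sigma^{1/4}.$$
By (6) and Chebyshev's inequality, $m_\varepsilon(s)\ge c_1/2$ outside a subset of $\mathcal O$ of measure $\lesssim\sigma^{1/4}$.

If $m_\varepsilon(s)\ge c_1/2$, then some $z\in D_r$ satisfies $\gamma(z)\in U$ and $|f_s(\gamma(z))|\lesssim\varepsilon\sqrt{\log(1/\varepsilon)}$. Apply (a) and the inverse function theorem on $\gamma(z)+\Pi$. For small $\varepsilon$ we obtain $x\in Z_s$ with
$$d(\gamma(z),x)\le\frac{\varepsilon}{2\sigma},\qquad\angle(\Pi,T_xZ_s)\ge2c_0.\tag{7}$$
Thus, for each pair $(\gamma,\Pi)$, there is a model in which a uniformly random $s\in\mathcal O$ satisfies (7) for some $z$ and $x$, except with probability $O(\varepsilon^{\delta/4})$.

**Step 4: all discs and all scales.** We have $r_\varepsilon/R_\varepsilon=\sigma^4$. By Cauchy's estimates, an $\varepsilon$-disc differs on $D_{r_\varepsilon}$ from its Taylor polynomial of degree $D$ by $O(R_\varepsilon\sigma^{4(D+1)})$. This is $o(\varepsilon)$ for a fixed $D=D(n)$. Modulo $\Lambda$, the Taylor coefficients are bounded.

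Hence there is a constant $Q$ and, for each small $\varepsilon$, a family of at most $\varepsilon^{-Q}$ pairs, each consisting of an $\varepsilon$-disc and a plane, that approximates every such pair within $\varepsilon$. Here discs are compared uniformly on $D_{r_\varepsilon}$ as maps to $A$, and planes are compared in the Grassmannian.

Choose an integer $N_0$ with $N_0\delta/4>Q+1$. In the ball $\mathcal O$ of each model, choose $N_0$ independent uniformly random points. By Step 3, the probability that some pair in the family satisfies (7) for none of the chosen points is
$$\lesssim\varepsilon^{-Q}\varepsilon^{N_0\delta/4}\le\varepsilon.$$
This is summable over dyadic $\varepsilon$. By Borel–Cantelli, almost surely there is no such failure for all sufficiently small dyadic $\varepsilon$. Approximation then gives the stated conclusion for every pair $(\gamma,\Pi)$. The general position conditions hold almost surely by Bertini's theorem. ∎

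## 5. Two rescaling lemmas

Both lemmas concern sequences, whose index we suppress. The first refines the point selection argument of Brody and Zalcman.

**Lemma 5.** *Fix $k\in\{1,2\}$ and $0<\alpha<1$. Let $P$ and $Q$ be sequences of holomorphic vector-valued forms on $\mathbb B^4$, of degrees $4$ and $k$, with $|P|\le|Q|^{4/k}$. Put $\Phi=|P||Q|^\alpha$, and suppose $\Phi(0)\to\infty$. After pulling back by maps $\zeta\mapsto p+t\zeta$ of the ball into itself, we can arrange that*
$$\Phi(0)\to\infty,\qquad R:=|Q(0)|\to\infty,\qquad\sup_{\mathbb B^4}|Q|\le R^{C}$$
*for a constant $C$.*

*Proof.* After rescaling by $1/2$, the forms are holomorphic near the closed ball. Put $m=4+k\alpha$. Let $p$ maximize $(1-|p|)^m\Phi(p)$, and pull back with $t=(1-|p|)/2$. Now $\Phi(0)\to\infty$, and $\Phi\le2^m\Phi(0)$ on the ball.

Since $\Phi(0)\le R^{4/k+\alpha}$, we have $R\to\infty$. Eventually
$$\Phi\le R^6,\qquad|P|\le\max(1,\Phi)\le R^6,\qquad|P(0)|\ge R^{-1}.$$
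The function $u=\log(R^6/|P|)$ is therefore nonnegative and superharmonic, with $u(0)\le7\log R$. It dominates the subharmonic function $\alpha\log|Q|$. For $|\zeta|\le1/2$, the mean value inequalities give
$$\alpha\log|Q(\zeta)|\le\operatorname*{mean}_{B(\zeta,1/2)}u\le2^8\operatorname*{mean}_{\mathbb B^4}u\le2^8\cdot7\log R.$$
A final rescaling by $1/2$ finishes the proof. ∎

**Lemma 6.** *Fix $C,\theta>0$. Let $R\to\infty$, and let $f_1,\dots,f_m$ be sequences of holomorphic maps from a fixed unit ball to fixed finite-dimensional normed spaces. Suppose $|f_i|\le R^C$ and $|f_i(0)|\ge R^{-C}$. Then there are points $p\to0$ such that, for every $i$,*
$$|f_i(p)|\gtrsim|f_i(0)|,\qquad\sup_{B(p,R^{-\theta})}|f_i-f_i(p)|=o(|f_i(p)|).$$

*Proof.* Put $t=R^{-\theta/2}$. For a sufficiently large fixed $D$, the Taylor polynomial $T_i$ of degree $D$ satisfies $|f_i-T_i|\le R^{-C-1}$ on $B(0,2t)$. Let $M_i=\max_{|\zeta|\le t}|T_i(\zeta)|$, so that $M_i\ge|f_i(0)|$.

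The polynomials $T_i(t\,\cdot)/M_i$ range over compact sets of nonzero polynomials. So the maximum on the closed unit ball of the product of their norms is bounded below. Each factor is at most $1$. Hence some $p$ with $|p|\le t$ satisfies $|T_i(p)|\gtrsim M_i$ for all $i$.

By equivalence of norms on polynomials of degree at most $D$, we have $|dT_i|\lesssim M_i/t$ on $B(0,2t)$. Thus $f_i$ varies by $O(tM_i+R^{-C-1})=o(M_i)$ on $B(p,t^2)$. ∎

## 6. Proof of Theorem B

Take the $Z_j$ of Proposition 4. Suppose that there is a sequence of maps $G:\mathbb B^4\to A$, none meeting any $Z_j$ transversally at any point, such that
$$\Phi=|{\textstyle\bigwedge^4}dG|\,|dG|^{1/5}$$
satisfies $\Phi(0)\to\infty$. All statements below hold sufficiently far along the sequence.

**Step 1: an almost isometric bidisc.** Apply Lemma 5 with $P=\bigwedge^4dG$ and $Q=dG$. We may then assume that $R=|dG(0)|\to\infty$ and $|dG|\le R^C$. At the origin,
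$$|{\textstyle\bigwedge^2}dG|^2\ge|{\textstyle\bigwedge^4}dG|\ge R^{-1/5}.$$
So Lemma 6 applies to $dG$, $\bigwedge^2dG$ and $\bigwedge^4dG$, with $\theta=1/100$. We obtain a ball $B(p,t)$, with $t=R^{-1/100}$, on which each of the three is constant up to relative error $o(1)$. Moreover, $\Phi(p)\ge1$ and $|dG(p)|\gtrsim R$.

Let $S\ge\nu$ be the two largest singular values of $dG(p)$. Then $S^{6/5}\nu^3\ge\Phi(p)\ge1$, so
$$S\to\infty,\qquad\nu\ge S^{-2/5},\qquad t\gtrsim S^{-1/100}.\tag{8}$$

Restrict $G$ to the plane through $p$ spanned by the corresponding singular directions, with unitary coordinates $(\zeta,\omega)$ centred at $p$. There are orthonormal vectors $e,e'$ such that, on the ball of radius $t$,
$$G_\zeta=S(e+o(1)),\qquad G_\omega=\nu e'+o(S),\qquad G_\zeta\wedge G_\omega=S\nu\,(e\wedge e'+o(1)).$$
The map $\psi=(S^{-1}\langle G-G(p),e\rangle,\ \omega)$ has differential $I+o(1)$. It is therefore injective, and its image contains the bidisc of radius $t/2$. Put
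$$\Gamma(z,w)=G\circ\psi^{-1}(z/S,\ w/\nu).$$
By (8), $\Gamma$ is defined for $|z|<S^{0.98}$ and $|w|<S^{-0.42}$. It satisfies
$$\langle\Gamma_z,e\rangle=1,\quad\langle\Gamma_w,e\rangle=0,\quad\Gamma_z=e+o(1),\quad\Gamma_z\wedge\Gamma_w=e\wedge e'+o(1).$$
Contracting the last identity with $\langle\cdot,e\rangle$ gives $\Gamma_w=e'+o(1)$. Thus, uniformly on this bidisc,
$$d\Gamma=(e,e')+o(1).\tag{9}$$

**Step 2: an $\varepsilon$-disc.** Choose a dyadic $\varepsilon$ with $S^{-0.45}\le\varepsilon<2S^{-0.45}$. Since $\delta\le1/120$,
$$R_\varepsilon\le S^{0.92},\qquad2\varepsilon/\sigma\le S^{-0.44}.$$
Put $\gamma_0(z)=\Gamma(z,0)$. There are two cases.

If $|\gamma_0''|\le\varepsilon^6$ on $D_{r_\varepsilon}$, then on that disc $\gamma_0$ is within $\varepsilon$ of the map $z\mapsto\gamma_0(0)+z\gamma_0'(0)$. This affine map is an $\varepsilon$-disc.

Otherwise, choose $z_0\in D_{r_\varepsilon}$ with $|\gamma_0''(z_0)|>\varepsilon^6$. The function $\zeta\mapsto\gamma_0''(z_0+S^{0.95}\zeta)$ is bounded by $1$ on the unit disc, by Cauchy's estimate. Apply Lemma 6 to it, with $S$ in place of $R$ and $\theta=1/100$. We obtain $z_1$ with $|z_1|\le2S^{0.95}$ such that $\gamma_0''$ is constant up to relative error $o(1)$ on $z_1+D_{S^{0.94}}$. Then $z\mapsto\gamma_0(z_1+z)$ is an $\varepsilon$-disc.

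In either case, apply Proposition 4 with $\Pi=\mathbb Ce+\mathbb Ce'$. We obtain $j$, $x\in Z_j$ and $z_*$ such that
$$|z_*|\le3S^{0.95},\qquad d(\Gamma(z_*,0),x)\le S^{-0.44},\qquad\angle(\Pi,T_xZ_j)\ge c_0.$$

**Step 3: a transverse intersection.** The $Z_j$ are finitely many compact submanifolds. So on a ball of fixed radius around $x$ we can write $Z_j=\{f=0\}$, where $f$ is a holomorphic map to $\mathbb C^2$ with uniformly bounded second derivatives, and $df(x)$ is an isometry on the normal space. The linear map $T=df(x)\circ(e,e')$ then satisfies $|T^{-1}|\le1/c_0$.

Consider the closed ball of radius $\rho=S^{-0.43}$ around $(z_*,0)$. It lies in the domain of $\Gamma$. By (9), we have $d(f\circ\Gamma)=T+o(1)$ on this ball, and $|f\circ\Gamma|=o(\rho)$ at its centre. Therefore
$$u\longmapsto u-T^{-1}f(\Gamma(u))$$
is a contraction of the ball into itself. At its fixed point, $f\circ\Gamma$ vanishes and has invertible differential. So $G$ meets $Z_j$ transversally, a contradiction. ∎

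## 7. The counterexamples

We use the following observation, as in [Ku].

**Lemma 7.** *Let $Z\subset A$ be a submanifold of codimension two. Let $\varphi:W\to A$ be a holomorphic map from a complex manifold, and suppose that the ideal of $Z$ pulls back to a locally principal ideal. Then no holomorphic map factoring through $\varphi$ meets $Z$ transversally at any point.*

*Proof.* Let $f_1,f_2$ be the pullbacks of local equations of $Z$. A principal ideal in a local ring is generated by one member of any generating set. So, say, $f_2=uf_1$. At a common zero, $df_2=u\,df_1$. ∎

### Proof of Theorem A

Take $A$ and the $Z_j$ from Theorem B. Blow up $Z_1$, then the preimage of $Z_2$, and so on. By the normal crossing condition, the equations of the $Z_j$ through any given point are disjoint pairs of local coordinates. So all the centres are smooth. They are connected because the $Z_j$ are connected, by the Lefschetz theorem.

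The resulting manifold $X$ is projective and birational to $A$, so it has Kodaira dimension zero. The ideal of every $Z_j$ becomes locally principal on $X$.

Let $F:\mathbb B^\ell\to X$ be holomorphic, with $\ell\ge4$. Let $\nu_1\ge\dots\ge\nu_\ell$ be the singular values of $d(\pi\circ F)(0)$. Restrict $\pi\circ F$ to the span of the first four singular directions. Lemma 7 and Theorem B give
$$(\nu_1\nu_2\nu_3\nu_4)^{21/20}\le\nu_1\nu_2\nu_3\nu_4\cdot\nu_1^{1/5}\le C.$$
Hence $\nu_1\cdots\nu_\ell\le(\nu_1\nu_2\nu_3\nu_4)^{\ell/4}\le C'$, with $C'$ independent of $F$. By the definition of $e_\ell$, this gives $e_\ell(\xi)\ge|\pi_*\xi|/C'$. ∎

### Proof of Corollary C

**(1)** Take the product of an example $X$ of dimension $n-k\ge4$ with $k$ curves of genus two. It has Kodaira dimension $k$.

Let $(F_1,F_2)$ be a map from $\mathbb B^n$ to this product, nondegenerate at $0$. The Schwarz lemma bounds $dF_2(0)$. Theorem A bounds the Jacobian of $\pi\circ F_1$ on $\ker dF_2(0)$. So the Jacobian of $(\pi\circ F_1,F_2)$ at $0$ is bounded, as required.

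**(2)** Let $Y$ be the Kummer manifold, obtained by blowing up the $2$-torsion subgroup $A[2]$ and dividing by $\pm1$. It is simply connected [Sp] and has Kodaira dimension zero. The ideal $\prod_jI_{Z_j}I_{-Z_j}$ is invariant and is trivial near $A[2]$, so it descends to $Y$.

Let $X'\to Y$ be a smooth projective principalization of this ideal that is an isomorphism outside its zero set. Then $X'$ is also simply connected and of Kodaira dimension zero. Let $E\subset X'$ be the divisor over $A[2]$. On $X'\setminus E$, the map to $A/\pm1$ lifts locally to $A$. These lifts satisfy the hypothesis of Lemma 7 for every $Z_j$, because each factor of an invertible product of ideals is invertible.

Near $E$ there are coordinates of the form $t=x_1^2$ and $u_i=x_i/x_1$. In these coordinates, one sees that constant $2$-forms and $4$-forms on $A$ induce holomorphic forms on $X'$, and that the $4$-forms are divisible by $t$.

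Given $F:\mathbb B^4\to X'$, let $Q$ and $P$ be the vector-valued forms obtained by pulling back the standard $2$-forms and $4$-forms. On any ball where $P$ does not vanish, $F$ avoids $E$ and induces a map $G$ to $A$, with $Q=\bigwedge^2dG$ and $P=\bigwedge^4dG$. In particular, $|P|\le|Q|^2$ everywhere.

Suppose that $|P(0)||Q(0)|^{1/20}$ is unbounded as $F$ varies. Lemmas 5 and 6 give, after rescaling, numbers $R\to\infty$ and balls $B(p,R^{-1/200})$ on which $P\ne0$, with
$$|P(p)||Q(p)|^{1/20}\ge1,\qquad|Q(p)|\gtrsim R.$$
Applying Theorem B to $G$ on these balls gives
$$R^{1/20}\lesssim|P(p)||Q(p)|^{1/10}\le|{\textstyle\bigwedge^4}dG(p)|\,|dG(p)|^{1/5}\lesssim R^{21/1000},$$
which is impossible. Since $|P|\le|Q|^2$, it follows that $|P(0)|$ is bounded.

As in the proof of Theorem A, for $\ell\ge4$ the pseudometric $e_\ell$ now dominates a multiple of the flat metric, on the Zariski open set where $X'\to A/\pm1$ is an isomorphism.

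**(3)** If a map from $\mathbb C^m$ has rank at least $\ell$ at a point, then rescaling shows that $e_\ell$ vanishes on a nonzero vector at the image point. The first assertions therefore follow from Theorem A.

Tori are Oka, and Oka manifolds are dominable. So $A$ is Oka and $X$ is not. One of the blow-ups leading from $A$ to $X$ must destroy the Oka property.

**(4)** Put $Z=\bigcup Z_j$, and choose a unit vector $v$ such that $\mathbb Cv$ is dense in $A$. For a unit square $\Sigma\subset\mathbb C$ of the standard grid, $Z-\Sigma v$ is a translate of a fixed finite union of Lipschitz images of $(2n-2)$-dimensional cubes. Its $\rho$-neighbourhood therefore has volume $O(\rho^2)$.

Summing over the squares, the set of $x\in A$ such that $d(x+\zeta v,Z)\le c(1+|\zeta|)^{-2}$ for some $\zeta$ has volume $O(c^2)$. So for small $c$ there is an $x$ with
$$d(x+\zeta v,Z)>c(1+|\zeta|)^{-2}\qquad(\zeta\in\mathbb C).$$
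The line $x+\mathbb Cv$ lifts to a dense entire curve in $X$.

The nondegenerate map
$$(z,w)\longmapsto x+\frac vz+\frac c4z^2w,\qquad0<|z|<1,\quad w\in v^\perp,\quad|w|<1,$$
also avoids $Z$, so it lifts to $X$. It pulls the holomorphic form $\langle dx,v\rangle$ back to $-dz/z^2$. Meromorphic maps between manifolds pull holomorphic forms back to holomorphic forms, so the map has no meromorphic extension. ∎

**Remark 8.** Some degeneration of $e_n$ near the exceptional divisor is unavoidable. Blow up $\{x=y=0\}$ in a unit polydisc with coordinates $(x,y,t)$. For $0<a<1$, the map $(w,z,t)\mapsto(a^{1-w},z,t)$ avoids the centre. In the chart $(x,y/x,t)$, its lift sends $0$ to $(a,0,0)$ with Jacobian $\log(1/a)$. This tends to infinity as $a\to0$.
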